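# The Gibbs phase rule for Bernoulli phases with positive surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite-range lattice spin systems in dimension $d\ge2$, at a point where finitely many phases coexist. We assume that each phase is a factor of an i.i.d. field and that mixing the phases has a cost of surface order. We prove that the Gibbs phase rule holds near this point, in the Banach space of interactions with a finite first moment: any $k$ of the phases coexist along a Lipschitz manifold of codimension $k-1$. No small parameter, symmetry, correlation inequality or rate of mixing is required. The phases may even be critical, and then the manifolds need not be differentiable. As an application we find the exact strong coupling asymptotics of the critical temperature of the Falicov–Kimball model. The proof replaces cluster expansions by entropy estimates on boundary terms.

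## 1. Introduction and motivation

The Gibbs phase rule predicts that $k$ phases coexist along a manifold of codimension $k-1$ in the space of interactions. For lattice systems it was put in mathematical form by Ruelle [Ru77], who derived it from a differentiability property of the pressure that he could not check in any example. The rule is a statement of stability: after a small change of the Hamiltonian, a first order transition should move but not disappear. Convexity alone does not give this, since a corner of a convex function can be rounded by an arbitrarily small perturbation.

On physical grounds, a first order transition is protected by the surface tension between the phases. Our purpose is to turn this principle into a theorem for general finite-range interactions. We outline the result here and postpone the full statements to Section 2. We use the sup norm $|\cdot|$ on $\mathbb Z^d$ and $\mathbb R^r$, and we write $\nu(g)$ for $\int g\,d\nu$.

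Let $S$ be a finite set, $d\ge2$ and $\Omega=S^{\mathbb Z^d}$, with shifts $(\vartheta_x\sigma)_y=\sigma_{x+y}$. An *interaction* is a translation-invariant family $\Psi=(\Psi_X)$, indexed by the finite non-empty sets $X\subset\mathbb Z^d$, where $\Psi_X$ is a real function of $\sigma_X$. We call $\mathcal B$ the Banach space of interactions with
$$\|\Psi\|:=\sum_{X\ni0}(1+\operatorname{diam}X)\,\|\Psi_X\|_\infty<\infty .\tag{1.1}$$
A *phase* of an interaction is an ergodic translation-invariant Gibbs measure. The inverse temperature is absorbed in the interaction.

We fix an interaction $\Phi$ of finite range, and we make three assumptions.

- **(H1)** $\Phi$ has finitely many phases $\mu_1,\dots,\mu_r$, with $r\ge2$.
- **(H2)** Each $\mu_q$ is *Bernoulli*: it is the image of an i.i.d. field under a measurable map commuting with the shifts.

Distinct ergodic measures are linearly independent. We can therefore fix a local function $f=(f_1,\dots,f_r):\Omega\to\mathbb R^r$, the *order parameter*, such that $\mu_q(f)=u_q$, the $q$-th basis vector. For a finite set $A$ let
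$$M_A:=\frac1{|A|}\sum_{x\in A}f\circ\vartheta_x .$$
We say that $A$ is *$\theta$-mixed* if $|M_A-u_q|>\theta$ for every $q$. The third assumption expresses positivity of the surface tension.

- **(H3)** $\Phi$ has a Gibbs measure $\mu$ with the following property. For every $\theta>0$ there is $\tau(\theta)>0$ such that, for all large $L$ and all finite families of disjoint cubes $Q_1,\dots,Q_n$ of side $L$,
$$\mu\big(Q_1,\dots,Q_n\text{ are all $\theta$-mixed}\big)\le e^{-\tau(\theta)L^{d-1}n}.\tag{1.2}$$

The question is to describe the phases of $\Phi+\Psi$ for small $\Psi\in\mathcal B$. Earlier work falls into three groups.

- Pirogov–Sinai theory [PS75, Za84, BI89] proves the phase rule at low temperature, when there are finitely many periodic ground states satisfying a Peierls condition. It has been extended to interactions of infinite range [Pa88], to restricted ensembles [BKL85] and to Kac potentials [LMP99]. In each case a small parameter makes contours rare and gives strong mixing within each phase.
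- Correlation inequalities and reflection positivity give coexistence in particular models, see e.g. [KS82, Ge11]. For ferromagnets, large deviation bounds of surface order are known far outside the perturbative regime [Pi96, CM04, Bo05, GKPPS26]. The positivity used in these proofs is lost under a generic perturbation.
- For slowly decaying perturbations the rule is false [DvE80, So82]. For instance, an arbitrarily weak antiferromagnetic tail $|x|^{-s}$ with $d<s\le d+1$ destroys the spontaneous magnetization of the Ising model [BCK07]. So the power of $\operatorname{diam}X$ in (1.1) cannot be lowered.

We show (Theorems 2.1 and 2.2) that (H1)–(H3) imply the phase rule. For small $\Psi$, every phase of $\Phi+\Psi$ is close to one of the $\mu_q$. Moreover, there are Lipschitz functions $p_1,\dots,p_r$, forming part of a coordinate system on $\mathcal B$, such that
$$\Phi+\Psi\text{ has a phase close to }\mu_q\quad\Longleftrightarrow\quad p_q(\Psi)=\max_jp_j(\Psi).\tag{1.3}$$
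The constants $\tau(\theta)$ may be arbitrarily small, and (H2) imposes no rate on the decay of correlations. In particular the result covers critical end points, where coexisting phases have infinite susceptibility.

The main difficulty is that $\Psi$ changes the weight of a droplet by a volume term, while (1.2) only provides a surface term. One needs to know the free energy of an arbitrary region up to a small multiple of its surface. This is usually obtained from a cluster expansion. We obtain it from the chain rule for entropy: the terms far from the boundary have a sign, and the terms near the boundary depend continuously on $\Psi$.

The contour argument that follows is modelled on Zahradník's treatment of unstable phases [Za84], with a random marking of contours in place of truncated weights. We also use couplings in the style of Ornstein theory [OW87, dHS97], and the averaging over cutting surfaces familiar from the theory of phase separation [BIV00, CP01].

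## 2. Main results

### 2.1. The model revisited

Fix $\rho\ge1$ such that $\Phi_X=0$ when $\operatorname{diam}X>\rho$, and such that $f$ depends only on the spins in $[-\rho,\rho]^d$. Set $C_f:=1+\|f\|_\infty$. Unless otherwise stated, $C$ and $c$ denote positive constants that depend only on $d,S,\Phi,f$.

For finite $V\subset\mathbb Z^d$, let $\partial V$ be the set of sites outside $V$ within distance $\rho$ of $V$. Let $b(V)$ be the number of nearest-neighbor edges from $V$ to $V^c$, so that $|\partial V|\le C\,b(V)$. We put
$$H_V^\Psi:=\sum_{X\subset V}\Psi_X,\qquad\bar\Psi:=\sum_{X\ni0}\frac{\Psi_X}{|X|}.$$
At most $d\,|X|\operatorname{diam}(X)\,b(V)$ translates of a set $X$ meet both $V$ and $V^c$. Hence
$$\sum_{X\cap V\ne\emptyset}\|\Psi_X\|_\infty\le\|\Psi\|\,|V|,\qquad\sum_{X\cap V\ne\emptyset,\ X\not\subset V}\|\Psi_X\|_\infty\le d\,\|\Psi\|\,b(V).\tag{2.1}$$
If $g$ is a function of $\sigma_X$, we write $[g]$ for the interaction with $[g]_{X+x}=g\circ\vartheta_x$ and no other terms.

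We denote by $\pi_V$ the Gibbs kernel of the *unperturbed* interaction. Thus $\pi_VF(\sigma)$ is the mean of $F$ when $\sigma_V$ is resampled with weight $\exp(-\sum_{X\cap V\ne\emptyset}\Phi_X)$.

A function is *$a$-Lipschitz on $A$* if it depends only on $\sigma_A$ and varies by at most $a$ when one spin is changed. Directly from the definition of $\pi_V$,
$$\text{if $F>0$ depends only on $\sigma_V$, then $\log\pi_VF$ is $C$-Lipschitz on $\partial V$.}\tag{2.2}$$

### 2.2. Pressure and equilibrium states

For a translation-invariant probability measure $\nu$ with specific entropy $s(\nu)$, let
$$F_\Psi(\nu):=s(\nu)-\nu(\bar\Phi+\bar\Psi),\qquad p(\Psi):=\max_\nu F_\Psi(\nu).\tag{2.3}$$
We add a constant to $\Phi$ so that $p(0)=0$. Then $|p(\Psi)|\le\|\Psi\|$.

We use the following standard facts [Ge11, Chapters 14–16]. The set $\mathcal G(\Psi)$ of maximizers in (2.3) is the set of translation-invariant Gibbs measures of $\Phi+\Psi$, and its elements are the mixtures of phases. Since $s$ is upper semicontinuous,
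$$\text{if $\Psi_n\to\Psi$ and $\nu_n\in\mathcal G(\Psi_n)$, every weak limit point of $(\nu_n)$ lies in $\mathcal G(\Psi)$.}\tag{2.4}$$
Finally, let $\mu$ be any Gibbs measure of $\Phi$. Along growing cubes $\Lambda$, the relative entropy of the marginals satisfies
$$\mathsf D(\nu_\Lambda\,\|\,\mu_\Lambda)=-F_0(\nu)\,|\Lambda|+o(|\Lambda|).\tag{2.5}$$

### 2.3. Main results

By (2.4), a phase of $\Phi+\Psi$ is close to a mixture of the $\mu_q$. It could still consist of very large domains of different phases. Our first theorem rules this out.

**Theorem 2.1 (Stability of the phases).** *Assume (H1)–(H3). For every $\eta>0$ there is $\epsilon>0$ such that, if $\|\Psi\|\le\epsilon$, every phase $\nu$ of $\Phi+\Psi$ satisfies $|\nu(f)-u_q|\le\eta$ for some $q$.*

We say that a phase has *type $q$* if $|\nu(f)-u_q|\le1/(4r)$. By Theorem 2.1 and (2.4), the phases of type $q$ converge weakly to $\mu_q$ as $\Psi\to0$. Let $J(\Psi)$ be the set of types of the phases of $\Phi+\Psi$.

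Every $\Psi\in\mathcal B$ has a unique decomposition $\Psi=\Pi\Psi-[h\cdot f]$, where $h\in\mathbb R^r$ and $\Pi\Psi$ belongs to
$$\mathcal B_0:=\{\Psi\in\mathcal B:\ \mu_q(\bar\Psi)=0\text{ for all }q\}.$$

**Theorem 2.2 (Gibbs phase rule).** *Assume (H1)–(H3). There are convex functions $p_1,\dots,p_r$ on $\mathcal B$, vanishing at $0$, such that*
$$\Psi\longmapsto\big(\Pi\Psi,\,p_1(\Psi),\dots,p_r(\Psi)\big)$$
*is a bi-Lipschitz bijection from $\mathcal B$ onto $\mathcal B_0\times\mathbb R^r$, and for all small $\Psi$*
$$p(\Psi)=\max_qp_q(\Psi),\qquad J(\Psi)=\{q:\ p_q(\Psi)=p(\Psi)\}.\tag{2.6}$$
*Moreover, as $\Psi\to0$,*
$$\mu_q(\bar\Psi)=\min_j\mu_j(\bar\Psi)+o(\|\Psi\|)\qquad\text{for all }q\in J(\Psi).\tag{2.7}$$

Thus, for every non-empty $J\subset\{1,\dots,r\}$, the set $\{\Psi:J(\Psi)=J\}$ is, near the origin, a non-empty Lipschitz manifold of codimension $|J|-1$. Coexistence of all $r$ types can always be restored by a field $h=O(\|\Psi\|)$. Relation (2.7) is the Clausius–Clapeyron equation, which gives the tangent cones of these manifolds at the origin.

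### 2.4. On the assumptions

Some positivity of the surface tension is necessary for stability. We write $|\cdot|_2$ for the Euclidean norm.

**Proposition 2.3.** *Assume (H1) and the conclusion of Theorem 2.1. For every $\eta>0$ there is $\tau>0$ such that, for all $L$, every cube $Q$ of side $L$ and every translation-invariant $\nu$,*
$$p(0)-F_0(\nu)\ge\frac\tau L\Big(1-\nu\big(|M_Q|_2^2\big)-\eta\Big).$$

So mixing the phases on the scale $L$ must cost a free energy of order $1/L$ per site. Assumption (H3) asks for the corresponding cost also when the mixed cubes are sparse. We do not know whether this stronger form is necessary.

Next we give examples. Let $K_c=K_c(d)$ be the critical coupling of the nearest-neighbor Ising ferromagnet. The first part of the following statement is a translation of known results.

**Proposition 2.4.** *Let $d\ge2$ and $K>K_c$.*

1. *The Ising model with coupling $K$ satisfies (H1)–(H3), with $r=2$.*
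2. *So does a pair $(\sigma,\sigma')$ of independent Ising models with couplings $K$ and $K_c$.*
3. *For this pair, let $\mathsf h(\Psi)$ be the unique small field such that both types occur for the perturbation $\Psi-\mathsf h(\Psi)[\sigma_0]$. The Lipschitz function $\mathsf h$ has points of non-differentiability in every neighborhood of $0$.*

The regularity in Theorem 2.2 therefore cannot be improved to $C^1$ in general. The example also shows that a critical phase may split into several phases of the same type.

### 2.5. Further results

The half-filled Falicov–Kimball model describes spinless fermions on $\mathbb Z^d$ coupled to classical variables $s_x=\pm1$. Its Hamiltonian is
$$\sum_{x,y}T_{xy}c_x^\dagger c_y+U\sum_x\big(c_x^\dagger c_x-\tfrac12\big)s_x,$$
where $T$ is the adjacency matrix. For large $U$, tracing out the fermions at inverse temperature $\beta$ gives an exponentially decaying interaction for the $s_x$ (see Section 6). Let $\beta_c(U)$ be the infimum of the $\beta$ for which this interaction has more than one Gibbs measure.

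Kennedy and Lieb [KL86] located the transition at $\beta$ of order $U$. We identify the constant.

**Theorem 2.5.** *For every $d\ge2$,*
$$\lim_{U\to\infty}\frac{\beta_c(U)}U=4K_c(d).$$
*For $d=2$ the limit equals $2\log(1+\sqrt2)$. If $K>K_c$ and $\beta=4KU$, there is checkerboard long-range order for all large $U$.*

We finally state the estimate that replaces the cluster expansion. It does not use (H3). Given $L$, a *block* is a cube $Lz+[0,L)^d$ with $z\in\mathbb Z^d$.

**Proposition 2.6 (Boundary terms).** *Assume (H1) and (H2). For every $\theta\in(0,\frac14]$ and every $L\ge L_0(\theta)$ there is $\epsilon>0$ with the following property. Suppose that $\|\Psi\|\le\epsilon$ and that some $\nu\in\mathcal G(\Psi)$ has $\nu(f_q)\ge1-2\theta$. Then, for every finite union of blocks $V$,*
$$\mu_q\big(\log\pi_Ve^{-H_V^\Psi}\big)\le p(\Psi)\,|V|+C\theta\,b(V).\tag{2.8}$$

It is essential that $\epsilon$ does not depend on $V$ and that $C$ does not depend on $\theta$.

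### 2.6. Organization of the paper

- Proposition 2.6 is proved in Section 3.
- Section 4 contains the coarse-graining argument and the proof of Theorem 2.1.
- Theorem 2.2 and Proposition 2.3 follow by convexity in Section 5.
- Theorem 2.5 is proved in Section 6.
- Appendix A contains a Peierls estimate, and Appendix B the proof of Proposition 2.4.

## 3. Proof of Proposition 2.6

Here and in Section 4 the parameters are chosen in the order $\theta,\ell,L,\epsilon$. The words "for small $\Psi$" mean "for $\|\Psi\|\le\epsilon(\theta,L)$".

We use (H2) in the following form. Realize $\sigma\sim\mu_q$ as a factor of an i.i.d. field $\xi$. For every $R$ there is a factor $\sigma^R$ of $\xi$ such that $\sigma_x^R$ depends only on $(\xi_y)_{|y-x|\le R}$, and
$$\delta_R:=\mathbb P(\sigma_x\ne\sigma_x^R)\longrightarrow0\qquad\text{as }R\to\infty.\tag{3.1}$$

### 3.1. A resampling lemma

We first construct a local function $D_q$ that measures how far a configuration is from $\mu_q$ after a local resampling. The first half of the proof is a form of the Følner independence of Bernoulli Markov fields [dHS97].

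**Lemma 3.1.** *For every $\theta>0$ there are an integer $\ell$, functions $D_1,\dots,D_r:\Omega\to[0,1]$, and Markov kernels $P_A$ indexed by the finite sets $A$, with the following properties.*

1. *$D_q$ depends only on the spins within distance $\ell+\rho$ of $0$, and $\mu_q(D_q)\le\theta$.*
2. *$P_A$ is an average of products of kernels $\pi_Q$, where the $Q$ are cubes of side $\ell$ that meet $A$.*
3. *If $G$ is $1$-Lipschitz on $A$, then for all $\sigma\in\Omega$, $\Psi\in\mathcal B$ and $\nu\in\mathcal G(\Psi)$,*
$$|P_AG(\sigma)-\mu_q(G)|\le\sum_{x\in A}\big(D_q(\vartheta_x\sigma)+\theta\big),\tag{3.2}$$
$$|\nu(G)-\mu_q(G)|\le|A|\,\big(\nu(D_q)+\theta+2\ell^d\|\Psi\|\big).\tag{3.3}$$

*Proof.* Let $Q=[0,\ell)^d$. For a configuration $\zeta$ on $\partial Q$, let $\mathsf W(\zeta)$ be the transportation distance, for the Hamming metric on $S^Q$, between $\pi_Q(\cdot\,|\,\zeta)$ and the marginal of $\mu_q$. By duality,
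$$\mathsf W(\zeta)=\pi_QG_\zeta(\zeta)-\mu_q(G_\zeta)$$
for some $G_\zeta$ which is $1$-Lipschitz on $Q$. The DLR equation and (3.1) give
$$\mu_q(\mathsf W)\le\mathbb E\max_\zeta\big(G_\zeta(\sigma)-\mathbb EG_\zeta(\sigma)\big)\le2\delta_R\ell^d+\mathbb E\max_\zeta\big(G_\zeta(\sigma^R)-\mathbb EG_\zeta(\sigma^R)\big).$$
By the bounded differences inequality, each variable in the last maximum is sub-Gaussian with variance parameter $O_R(\ell^d)$. There are $|S|^{|\partial Q|}$ of them, so the last term is $O_R(\ell^{d-1/2})$. Letting $\ell\to\infty$ and then $R\to\infty$, we get $\mu_q(\mathsf W)=o(\ell^d)$.

For $y\in Q$, let $\kappa_y(\sigma)$ be the probability of a disagreement at $y$ in an optimal coupling for $\mathsf W(\sigma_{\partial Q})$. Put $\kappa_y:=1$ for the other sites $y\in[0,\ell+\rho)^d$, and define
$$D_q:=(\ell+\rho)^{-d}\sum_{y\in[0,\ell+\rho)^d}\kappa_y\circ\vartheta_{-y}.$$
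Property 1 holds for all $q$ if $\ell$ is large.

To define $P_A$, pick $v$ uniformly in $[0,\ell+\rho)^d$. Then resample with $\pi$ each of the *cells* $Q+v+(\ell+\rho)z$, $z\in\mathbb Z^d$, that meets $A$. Distinct cells are at distance larger than $\rho$, so they are resampled independently.

Let $\bar G$ be the mean of $G$ when instead the cells receive independent samples of the marginal of $\mu_q$, and all other sites receive a fixed spin. Coupling cell by cell gives
$$|P_AG(\sigma)-\bar G|\le\sum_{x\in A}D_q(\vartheta_x\sigma).$$
Integrating against $\mu_q=\mu_qP_A$ gives $|\mu_q(G)-\bar G|\le\theta|A|$. This proves (3.2).

Finally, $\nu$ is invariant when the cells are resampled one after the other with the kernels of $\Phi+\Psi$. By (2.1), each of these kernels is within total variation distance $2\ell^d\|\Psi\|$ of the unperturbed one. The latter depends only on spins that are never changed. Hence $|\nu(G)-\nu(P_AG)|\le2\ell^d\|\Psi\|\,|A|$, and (3.3) follows from (3.2). ∎

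### 3.2. The entropy of a block

Fix a metric for the weak topology. For $\nu\in\mathcal G(\Psi)$, let $\nu^0=\sum_q\lambda_q\mu_q$ be a closest point of $\mathcal G(0)$. By (2.4) and compactness, every weakly continuous function $\Theta$ on probability measures satisfies
$$\sup_{\nu\in\mathcal G(\Psi)}|\Theta(\nu)-\Theta(\nu^0)|\longrightarrow0\qquad\text{as }\Psi\to0.\tag{3.4}$$

We write $\mathsf H_\nu(A\,|\,A')$ for the conditional entropy of $\sigma_A$ given $\sigma_{A'}$, and $\mathsf I_\nu(A:A')$ for their mutual information. Let $B$ be a block and $U$ a union of other blocks. We denote by $k_i(B,U)\in\{0,1,2\}$ the number of blocks $B\pm Le_i$ contained in $U$.

The next lemma says that each face of $B$ contributes separately to $\mathsf H_\nu(B\,|\,U)$. Surface entropies of a related kind were introduced by Föllmer and Ort [FO88].

**Lemma 3.2.** *For every $L$ and $q$ there are numbers $\alpha_0^q,\dots,\alpha_d^q$ with the following property. Put $\alpha_i(\nu):=\sum_q\lambda_q\alpha_i^q$. If $L\ge L_0(\theta)$ and $\Psi$ is small, then for all $\nu\in\mathcal G(\Psi)$ and all $B,U$,*
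$$\Big|\mathsf H_\nu(B\,|\,U)-\alpha_0(\nu)+\sum_{i=1}^d\alpha_i(\nu)\,k_i(B,U)\Big|\le\theta L^{d-1}.\tag{3.5}$$

*Proof.* Let $B^*$ be the cube of side $3L$ concentric with $B$. Then
$$\mathsf H_\nu\big(B\,|\,U\cup(B^*)^c\big)\le\mathsf H_\nu(B\,|\,U)\le\mathsf H_\nu(B\,|\,U\cap B^*),$$
and the three conditioning sets have the same $k_i$. We may thus assume that $U\subset B^*$ or $U\supset(B^*)^c$. Up to translation, only finitely many cases remain.

*Step 1: reduction to the $\mu_q$.* If $U\subset B^*$, then $\mathsf H_\nu(B\,|\,U)$ is a weakly continuous function of $\nu$. If $U\supset(B^*)^c$, it is the $\nu$-mean of the entropy of $\sigma_B$ under the Gibbs kernel of $\Phi+\Psi$ in $U^c$. As $\Psi\to0$, this integrand converges uniformly to the corresponding local function for $\Phi$.

In both cases (3.4) gives $|\mathsf H_\nu(B\,|\,U)-\mathsf H_{\nu^0}(B\,|\,U)|\le1$ for small $\Psi$. Conditioning on the index of the mixture, we also have
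$$0\le\mathsf H_{\nu^0}(B\,|\,U)-\sum_q\lambda_q\mathsf H_{\mu_q}(B\,|\,U)\le\log r.$$
It remains to prove (3.5) for $\nu=\mu_q$, with an error $o(L^{d-1})$. We drop the subscript $\mu_q$ and set $\alpha_0^q:=\mathsf H(B)$, so that $\mathsf H(B\,|\,U)=\alpha_0^q-\mathsf I(B:U)$.

*Step 2: additivity over faces.* For a set $A$, let $A'$ be the set of its sites within distance $\rho$ of $A^c$. If $A$ or $A^c$ is finite, then $\sigma_A$ and $\sigma_{A^c}$ are independent given $\sigma_{A'}$. Applying this to $B$ and then to $U$,
$$\mathsf I(B:U)=\mathsf I(B':U')=\mathsf H(B')+\mathsf H(U')-\mathsf H(B'\cup U').\tag{3.6}$$

Delete from $B'$ and $U'$ the sites having at least two coordinates within $\sqrt L$ of $L\mathbb Z$. This changes (3.6) by $O(L^{d-3/2})$. What remains is a bounded number of *plates* of thickness $\rho$, one for each block face in the boundary of $B$ and one for each block face in the boundary of $U$. Plates attached to different faces are at distance at least $\sqrt L-\rho$.

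By Fano's inequality and (3.1), the entropies of $\sigma_A$ and $\sigma_A^R$ differ by at most $\delta_R'|A|$, where $\delta_R'\to0$. The restrictions of $\sigma^R$ to sets at mutual distances larger than $2R$ are independent. Hence each entropy in (3.6) is additive over faces, up to $o(L^{d-1})$.

All terms cancel except those of the faces common to $B$ and $U$. Such a face contributes the mutual information of the two plates on its two sides. By translation invariance this depends only on the normal direction $e_i$, and we call it $\alpha_i^q$. ∎

### 3.3. Proof of relation (2.8)

Order the blocks lexicographically, and let $B^<$ be the union of the blocks that precede $B$. For every translation-invariant $\nu$ one has $\mathsf H_\nu(B\,|\,B^<)=s(\nu)L^d$, by the usual formula for the specific entropy applied to the field of blocks.

Let $n_i$ be the number of blocks $B\subset V$ with $B+Le_i\not\subset V$. Then $b(V)=2L^{d-1}\sum_in_i$.

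*Upper bound on the entropy of $\nu$.* By the chain rule,
$$\mathsf H_\nu(V\,|\,V^c)=\sum_{B\subset V}\mathsf H_\nu(B\,|\,B^<\cup V^c).$$
If all the blocks $B+Le_i$ lie in $V$, we bound the summand by $\mathsf H_\nu(B\,|\,B^<)$. Otherwise we compare it with $\mathsf H_\nu(B\,|\,B^<)$ by using (3.5) twice. This gives
$$\mathsf H_\nu(V\,|\,V^c)\le s(\nu)|V|-\sum_i\alpha_i(\nu)n_i+C\theta\,b(V).\tag{3.7}$$

*Lower bound on the entropy of $\mu_j$.* Let $W$ be the union of the blocks that meet $\partial V$. There are at most $C\sum_in_i$ of them. Under $\mu_j$, the Markov property gives $\mathsf H(V\,|\,V^c)=\mathsf H(V\cup W)-\mathsf H(W)$. By the chain rule, this equals
$$\sum_{B\subset V}\mathsf H\big(B\,|\,B^<\cap(V\cup W)\big)+\sum_{B\subset W}\Big[\mathsf H\big(B\,|\,B^<\cap(V\cup W)\big)-\mathsf H\big(B\,|\,B^<\cap W\big)\Big].$$
Each term of the first sum is at least $s(\mu_j)L^d$. By (3.5), each bracket is within $2\theta L^{d-1}$ of $-\sum_i\alpha_i^j\mathbf 1\{B-Le_i\subset V\}$. Therefore
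$$\mathsf H_{\mu_j}(V\,|\,V^c)\ge s(\mu_j)|V|-\sum_i\alpha_i^jn_i-C\theta\,b(V).\tag{3.8}$$

*Partition functions.* Define
$$Z_V^\Psi:=\sum_{\sigma_V}\exp\Big(-\sum_{X\cap V\ne\emptyset}\Phi_X-H_V^\Psi\Big),\qquad E_V:=\sum_{X\cap V\ne\emptyset}\frac{|X\setminus V|}{|X|}\,\Phi_X.$$
Then $\pi_Ve^{-H_V^\Psi}=Z_V^\Psi/Z_V^0$, and both $\log Z_V^\Psi$ and $\log Z_V^0$ are $C$-Lipschitz on $\partial V$. The DLR equation for $\nu$ and (2.1) yield
$$\nu(\log Z_V^\Psi)=\mathsf H_\nu(V\,|\,V^c)-|V|\,\nu(\bar\Phi+\bar\Psi)-\nu(E_V)+O\big(\|\Psi\|\,b(V)\big).$$
The same identity holds for each $\mu_j$, with $\Psi=0$.

The function $E_V$ has at most $C\,b(V)$ non-zero terms. So (3.4) gives $|\nu(E_V)-\nu^0(E_V)|\le\theta\,b(V)$ for small $\Psi$. We insert (3.7) and (3.8), and recall that $F_\Psi(\nu)=p(\Psi)$ and $F_0(\mu_j)=0$. The terms containing the $\alpha_i$ cancel, and we get
$$\nu(\log Z_V^\Psi)\le p(\Psi)|V|+\nu^0(\log Z_V^0)+C\theta\,b(V).\tag{3.9}$$

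We now use the assumption $\nu(f_q)\ge1-2\theta$. By (3.4), for small $\Psi$,
$$\lambda_q=\nu^0(f_q)\ge1-3\theta,\qquad\nu(D_q)\le\nu^0(D_q)+\theta\le5\theta.$$
By (3.3), we may replace both $\nu$ and $\nu^0$ by $\mu_q$ in (3.9), at a cost $C\theta\,b(V)$. This is (2.8). ∎

## 4. Proof of Theorem 2.1

We introduce contours and state a bound on their probability, from which the theorem is quickly deduced. The rest of the section proves that bound.

### 4.1. Coarse-grained decomposition

Fix $\theta\in(0,\frac14]$. Let $\ell$ and $D_q$ be given by Lemma 3.1, and let $L\ge\ell+\rho$.

We identify the block $Lz+[0,L)^d$ with $z$. Distances between blocks, and diameters of sets of blocks, refer to the sup distance between the indices. Two blocks are *adjacent* if they are at distance $1$, and connectedness refers to this adjacency. We write $\#V$ for the number of blocks in $V$, while $|V|$ remains the number of sites.

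A block $B$ is *$q$-good* if
$$|M_B-u_q|\le\theta\qquad\text{and}\qquad L^{-d}\sum_{x\in B}D_q\circ\vartheta_x\le3\theta.$$
This event depends only on the spins in $B^*$, and it holds for at most one $q$. A block $B$ is *defective* if there is no $q$ such that all blocks of $B^*$ are $q$-good.

The following lemma, proved in Appendix A, is our only use of (H3).

**Lemma 4.1.** *There is $c_0>0$, independent of $\theta$, such that for every $\theta\in(0,\frac14]$ there are arbitrarily large $L$ for which*
$$\mu(\text{all blocks of $\Delta$ are defective})\le\exp\big(-c_0\,\theta^{1-1/d}L^{d-1}\,\#\Delta\big)\tag{4.1}$$
*for every finite set of blocks $\Delta$.*

The exponent $1-1/d$ comes from isoperimetry. It allows (4.1) to absorb errors of size $C\theta L^{d-1}$ per block.

A block is *correct* if there is no defective block within distance $6$ of it. In that case all blocks within distance $7$ are $q$-good for the same $q$, which we call the *label* of the block. A *contour* is a connected component of the set of incorrect blocks.

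The *hull* $\hat\gamma$ of a finite contour $\gamma$ is the complement of the infinite component of $\gamma^c$. We use the following standard facts.

- The hulls of two finite contours are nested or disjoint.
- $\operatorname{diam}\hat\gamma=\operatorname{diam}\gamma$ and $\#\hat\gamma\le(\#\gamma)^d$.
- A block of $\hat\gamma$ adjacent to a block outside $\hat\gamma$ belongs to $\gamma$.
- The blocks outside $\hat\gamma$ that are adjacent to $\gamma$ form a connected set [Ti13].

The blocks in the last item are correct, so they share a label $q(\gamma)$.

Consider a family of finite contours with disjoint hulls. To *fill* them, give the label $q(\gamma)$ to all blocks of $\hat\gamma$, and keep the labels of the correct blocks outside these hulls. Then
$$\text{after filling, adjacent labelled blocks have the same label.}\tag{4.2}$$
Indeed, suppose that $B\in\hat\gamma$ is adjacent to $B'\notin\hat\gamma$. Then $B'$ is correct with label $q(\gamma)$. It does not lie in another hull $\hat\gamma'$ of the family, because it would then belong to $\gamma'$.

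### 4.2. General strategy

**Proposition 4.2.** *For every sufficiently small $\theta$, one can choose $L$ and $\epsilon$ so that, for $\|\Psi\|\le\epsilon$, $\nu\in\mathcal G(\Psi)$ and every block $B$,*
$$\nu(B\text{ belongs to a contour of diameter at least }n)\le\theta^n\qquad\text{for all }n\ge1.\tag{4.3}$$

*Proof of Theorem 2.1, assuming Proposition 4.2.* By (4.3), all contours are $\nu$-a.s. finite. If $B\in\hat\gamma$, then for some $j\ge0$ the block $B+jLe_1$ belongs to $\gamma$ and $\operatorname{diam}\gamma\ge\max(j,1)$. Hence $B$ lies in some hull with probability at most $\theta+\sum_{j\ge1}\theta^j\le3\theta$. By Borel–Cantelli, it lies in finitely many hulls.

Fill all contours whose hull is maximal. Every block is then labelled, and by (4.2) all blocks have the same random label $\mathsf q$. Blocks outside the hulls are $\mathsf q$-good. So, for every cube $\Lambda$ made of blocks,
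$$\nu\big(|M_\Lambda-u_{\mathsf q}|\big)\le(1+3C_f)\,\theta.$$
If $\nu$ is ergodic, then $M_\Lambda\to\nu(f)$ in $L^1(\nu)$. Hence $|\nu(f)-u_q|\le(1+3C_f)\theta$ for some $q$. Since $\theta$ can be taken arbitrarily small, the theorem follows. ∎

We prove Proposition 4.2 in three steps.

1. We turn (2.8) into a bound valid for every boundary condition, on the event that the blocks near the boundary are $q$-good.
2. We remove the assumption that $\mathcal G(\Psi)$ contains a measure close to $\mu_q$. The price is a small penalty for each block that is not $q$-good.
3. We interpret this penalty as the probability that no contour is marked, and we sum over the marked contours.

### 4.3. First step: arbitrary boundary conditions

For a finite union of blocks $V$, let $V_{(k)}$ be the union of its blocks at distance larger than $k$ from $V^c$. Put $\operatorname{rim}V:=V\setminus V_{(4)}$. Let $\mathcal E_q(V)$ be the event that all blocks of $\operatorname{rim}V$ are $q$-good.

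**Lemma 4.3.** *Let $L$ be large and $\Psi$ small. Suppose that some $\nu\in\mathcal G(\Psi)$ has $\nu(f_q)\ge1-2\theta$. Then, for every $V$ and every boundary condition,*
$$\pi_V\big(e^{-H_V^\Psi}\mathbf 1_{\mathcal E_q(V)}\big)\le\exp\big(p(\Psi)|V|+C\theta L^{d-1}\,\#\operatorname{rim}V\big).\tag{4.4}$$

*Proof.* Put $\mathsf e:=\theta L^{d-1}\,\#\operatorname{rim}V$, and assume $\|\Psi\|\le\theta/L$. For $v\in[0,L)^d$ define
$$W_v:=V_{(2)}+v,\qquad F:=\exp\big(-H^\Psi_{V_{(4)}}\big),\qquad G_v:=\log\pi_{W_v}F,\qquad P_v:=P_{\partial W_v}.$$
We have $V_{(3)}\subset W_v\subset V_{(1)}$. Since $L\ge\ell+\rho$, every cube of side $\ell$ that meets $\partial W_v$ lies in $\operatorname{rim}V$. Hence $\pi_VP_v=\pi_V$, and $P_v$ does not change the spins on which $F$ depends.

By definition, $\pi_{W_v}(Fe^{-G_v})=1$. Jensen's inequality then gives
$$1=\pi_V\big(Fe^{-G_v}\big)=\pi_V\big(F\,P_ve^{-G_v}\big)\ge\pi_V\big(Fe^{-P_vG_v}\big).$$
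Averaging over $v$ and using Jensen's inequality again,
$$\pi_V\Big(F\exp\Big(-L^{-d}\sum_vP_vG_v\Big)\Big)\le1.\tag{4.5}$$

We bound the exponent on $\mathcal E_q(V)$. By (2.2) and (3.2),
$$P_vG_v\le\mu_q(G_v)+C\sum_{x\in\partial V_{(2)}}\big(D_q\circ\vartheta_{x+v}+\theta\big).$$
For $x\in\partial V_{(2)}$, the cube $x+[0,L)^d$ meets at most $2^d$ blocks, all in the rim. On $\mathcal E_q(V)$, the average over $v$ of the last sum is therefore at most $C\mathsf e$.

By (2.1), translation invariance and Proposition 2.6,
$$\mu_q(G_v)\le\mu_q\Big(\log\pi_{V_{(2)}}e^{-H^\Psi_{V_{(2)}}}\Big)+\mathsf e\le p(\Psi)|V|+C\mathsf e.$$
Since $e^{-H_V^\Psi}\le e^{\mathsf e}F$, relation (4.4) follows from (4.5). ∎

### 4.4. Second step: unstable phases

Let $N_q(V)$ be the number of blocks of $V$ that are not $q$-good.

**Lemma 4.4.** *Let $L$ be large and $\Psi$ small. There are numbers $a_1,\dots,a_r\in[0,1]$ such that the functions*
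$$Y_q(V):=\exp\big(-H_V^\Psi-C_f\,a_qN_q(V)\big)\,\mathbf 1_{\mathcal E_q(V)}$$
*satisfy, for all $q$, all $V$ and all boundary conditions,*
$$\pi_VY_q(V)\le\exp\big(p(\Psi)|V|-\theta a_q\,\#V+C\theta L^{d-1}\,\#\operatorname{rim}V\big).\tag{4.6}$$

*Proof.* For $t\ge0$ let
$$\varphi(t):=p(\Psi-t[f_q])-(1-2\theta)t.$$
Testing (2.3) with $\mu_q$ gives $\varphi(t)\ge2\theta t-\|\Psi\|$, while $\varphi(0)\le\|\Psi\|$. So $\varphi$ has a minimizer $t_q\le\|\Psi\|/\theta$. The interaction $\Psi':=\Psi-t_q[f_q]$ is small when $\Psi$ is, and
$$p(\Psi')\le p(\Psi)+(1-2\theta)t_q.\tag{4.7}$$

If $t>t_q$ and $\nu_t\in\mathcal G(\Psi-t[f_q])$, then
$$0\le\varphi(t)-\varphi(t_q)\le(t-t_q)\big(\nu_t(f_q)-1+2\theta\big).$$
Letting $t\downarrow t_q$ and using (2.4), we find $\nu\in\mathcal G(\Psi')$ with $\nu(f_q)\ge1-2\theta$. Thus Lemma 4.3 applies to $\Psi'$.

Set $a_q:=t_qL^d$, which is at most $1$ for small $\Psi$. The average of $f_q$ is at least $1-\theta$ on a $q$-good block, and at least $1-C_f$ on any block. Therefore
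$$-H_V^{\Psi'}\ge-H_V^\Psi+a_q\big((1-\theta)\,\#V-C_fN_q(V)\big)-Ct_qL^{d-1}\,\#\operatorname{rim}V.$$
Combining this with (4.4) for $\Psi'$ and with (4.7) gives (4.6). ∎

### 4.5. Third step: proof of Proposition 4.2

Fix $n\ge1$ and a large cube $\Lambda$ made of blocks. Let $\mathcal N$ be the number of blocks of $\Lambda$ that belong to contours of diameter at least $n$. We show that, as $\Lambda\uparrow\mathbb Z^d$,
$$\log\mu\big(e^{\mathcal N-H_\Lambda^\Psi}\big)\le p(\Psi)|\Lambda|+\theta^n\,\#\Lambda+o(\#\Lambda).\tag{4.8}$$

This suffices. Indeed, $\mathcal N$ depends only on the spins within a bounded distance of $\Lambda$. For $\nu\in\mathcal G(\Psi)$, the entropy inequality, (2.5) and (4.8) give
$$\nu(\mathcal N)\le\big(\nu(\bar\Psi)-F_0(\nu)+p(\Psi)\big)|\Lambda|+\theta^n\,\#\Lambda+o(\#\Lambda).$$
The first term on the right vanishes, and (4.3) follows.

**Marking the contours.** Let $\gamma_\infty$ be the union of $\Lambda^c$ and of all contours that meet $\Lambda^c$ or are adjacent to it. The other contours are called *inner*.

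Given $\sigma$, we go through the inner contours in order of decreasing hull size. A contour is *eligible* if all inner contours whose hull strictly contains its own have been marked. Only eligible contours can be marked. An eligible contour $\gamma$ is always marked if $\operatorname{diam}\gamma\ge n$. Otherwise it is marked with probability
$$1-\exp\big(-C_f\,a_{q(\gamma)}\,\#\hat\gamma\big).$$
In either case, the probability of marking is at most
$$w(\gamma):=C_f\,a_{q(\gamma)}(\#\gamma)^d+\mathbf 1\{\#\gamma\ge n\}.$$

Let $\Gamma$ be the union of $\gamma_\infty$ and the marked contours, and put $g:=\#(\Gamma\cap\Lambda)$. All inner contours of diameter at least $n$ are eligible and marked, so $\mathcal N\le g$.

Call a contour *hidden* if it is eligible but not marked. The hulls of the hidden contours are disjoint from one another and from $\Gamma$, and they contain all unmarked inner contours. Fill the hidden contours, and let $V_q$ be the set of blocks of $\Lambda\setminus\Gamma$ with label $q$. We call $\mathcal P=(\Gamma,V_1,\dots,V_r)$ the *pattern*.

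**The weight of a pattern.** Let $W_q$ be the set of blocks within distance $4$ of $V_q$. By (4.2), a block of $V_q$ that has a neighbor outside $V_q$ is adjacent to $\Gamma$. Such a block is correct and lies in no hidden hull. So all blocks within distance $7$ of it are $q$-good. This has two consequences.

- All blocks of $W_q\setminus V_q$ are $q$-good. In particular $\mathcal E_q(W_q)$ holds, and every block counted by $N_q(W_q)$ lies in a hidden hull with label $q$.
- For $q\ne q'$, the sets $W_q$ and $W_{q'}$ are at distance at least $7$.

Next let $\Gamma^\circ$ be the set of blocks whose $6$-neighborhood is contained in $\Gamma$ and meets $\Lambda$. Then $\#\Gamma^\circ\le13^dg$. Every block of $\Gamma\cap\Lambda$ is within distance $6$ of a defective block, and that block belongs to $\Gamma^\circ$. Hence the event
$$\mathcal D:=\{\text{at least $13^{-d}g$ blocks of $\Gamma^\circ$ are defective}\}$$
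occurs. The set $\Gamma^\circ$ is at distance at least $3$ from every $W_q$. Since defectiveness of a block is determined within distance $2$, the event $\mathcal D$ does not depend on the spins in the $W_q$.

Let $g_0$ be the number of blocks outside $\Lambda$ that are adjacent to $\Lambda$. The sets $W_q\setminus V_q$ contain the rims of the $W_q$, and they have at most $C(g+g_0)$ blocks in total. By (2.1), both $H_\Lambda^\Psi$ and $\sum_qH_{W_q}^\Psi$ differ from $\sum_qH_{V_q}^\Psi$ by at most $C\|\Psi\|L^d(g+g_0)$.

Fix a pattern $\mathcal P$ that can occur, and assume $\|\Psi\|L^d\le1$. The preceding observations give
$$e^{-H_\Lambda^\Psi}\,\mathbb P(\mathcal P\,|\,\sigma)\le e^{C(g+g_0)}\,\mathbf 1_{\mathcal D}\prod_qY_q(W_q)\prod_{\gamma\text{ marked}}w(\gamma).$$
We integrate against $\mu$. We apply the DLR equation and (4.6) in $W_1,\dots,W_r$ in turn. We then bound $\mu(\mathcal D)$ by (4.1) and a union bound over the subsets of $\Gamma^\circ$. The result is
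$$\mu\big(e^{\mathcal N-H_\Lambda^\Psi}\,\mathbb P(\mathcal P\,|\,\sigma)\big)\le e^{p(\Psi)|\Lambda|+CL^{d-1}g_0}\,\mathsf w(\mathcal P),\tag{4.9}$$
where
$$\mathsf w(\mathcal P):=e^{-\mathsf Kg}\prod_qe^{-\theta a_q\#V_q}\prod_{\gamma\text{ marked}}w(\gamma),\qquad\mathsf K:=\big(13^{-d}c_0\,\theta^{1-1/d}-C\theta\big)L^{d-1}-C.$$
For small $\theta$, the coefficient of $L^{d-1}$ in $\mathsf K$ is positive. We can then make $\mathsf K$ as large as we wish by the choice of $L$.

**The sum over patterns.** A *decorated contour* is a connected set of blocks together with a label on each block adjacent to it. At most $C_1^j$ decorated contours of size $j$ contain a given block, where $C_1=C_1(d,r)$.

We build a pattern by first choosing $\gamma_\infty$ with its decoration. The set $\gamma_\infty\cap\Lambda$, together with the $g_0$ blocks around $\Lambda$, is connected. So for large $\mathsf K$ this choice has total weight at most
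$$\sum_{j\ge0}C_1^{j+g_0}e^{-\mathsf Kj}\le2C_1^{g_0}.$$

We then scan the blocks of $\Lambda$ in lexicographic order, skipping those in the contours already chosen. When we reach $B$, the status of the earlier block $B':=B-Le_d$ is known. There are two cases.

- If $B'\in\Gamma$, then $B\notin\Gamma$, and the label of $B$ is given by a decoration. There is no choice to make, and $B$ contributes a factor at most $1$.
- If $B'\in V_q$, then either $B\in V_q$, or $B$ is the first block of a new marked contour $\gamma$. In the latter case $B'\notin\hat\gamma$, so $q(\gamma)=q$.

In the second case the available choices have total weight at most
$$e^{-\theta a_q}+\sum_{j\ge1}\big(C_1e^{-\mathsf K}\big)^j\big(C_f\,a_q\,j^d+\mathbf 1\{j\ge n\}\big)\le e^{-\theta a_q}+\frac{\theta a_q}2+\theta^n\le1+\theta^n.$$
The first inequality holds for all $n$ once $\mathsf K$ is large in terms of $\theta$. The second uses $e^{-x}+x/2\le1$ on $[0,1]$.

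Consequently
$$\sum_{\mathcal P}\mathsf w(\mathcal P)\le2C_1^{g_0}(1+\theta^n)^{\#\Lambda}.$$
Since $g_0=o(\#\Lambda)$, summing (4.9) over $\mathcal P$ proves (4.8). ∎

## 5. Proof of Theorem 2.2 and Proposition 2.3

*Proof of Theorem 2.2.* Let $\mathcal K_q$ be the compact set of translation-invariant measures with $|\nu(f)-u_q|\le1/(4r)$. Define
$$p_q(\Psi):=\max_{\nu\in\mathcal K_q}F_\Psi(\nu).$$
This function is convex and $1$-Lipschitz, and $p_q(0)=0$. Also $p_q(\Psi)\le p(\Psi)$, with equality exactly when $\mathcal G(\Psi)$ meets $\mathcal K_q$.

By Theorem 2.1, every phase has a type when $\Psi$ is small. If $q\in J(\Psi)$, then $\mathcal G(\Psi)$ meets $\mathcal K_q$. If $q\notin J(\Psi)$, every mixture of phases has $\nu(f_q)\le1/(4r)$, so $\mathcal G(\Psi)$ does not meet $\mathcal K_q$. This proves (2.6).

For $\Psi_0\in\mathcal B_0$ and $h\in\mathbb R^r$ we have
$$p_q\big(\Psi_0-[h\cdot f]\big)=h_q+\max_{\nu\in\mathcal K_q}\big\{F_{\Psi_0}(\nu)+h\cdot(\nu(f)-u_q)\big\}.$$
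The maximum is $\frac14$-Lipschitz in $h$ and $1$-Lipschitz in $\Psi_0$. By the contraction principle, $h\mapsto(p_1,\dots,p_r)$ is a bijection of $\mathbb R^r$, and its inverse is jointly Lipschitz in $\Psi_0$ and $(p_1,\dots,p_r)$. This is the bi-Lipschitz property.

Finally, let $\nu$ be a phase of type $q$. For every $j$,
$$-\mu_j(\bar\Psi)\le p(\Psi)=F_0(\nu)-\nu(\bar\Psi)\le-\nu(\bar\Psi).$$
Let $\mathrm{TV}_R$ be the total variation distance between the marginals on $[-R,R]^d$. Then
$$|\nu(\bar\Psi)-\mu_q(\bar\Psi)|\le2\|\Psi\|\big(\mathrm{TV}_R(\nu,\mu_q)+1/R\big).$$
As $\Psi\to0$ we have $\nu\to\mu_q$. Since $R$ is arbitrary, (2.7) follows. ∎

*Proof of Proposition 2.3.* Consider the repulsive Kac interaction
$$\Psi_L:=\frac\tau L\sum_y\frac{|Q\cap(Q-y)|}{|Q|^2}\,\big[f\cdot(f\circ\vartheta_y)\big].$$
Each term depends on boundedly many spins, within a set of diameter at most $L+2\rho$. Hence $\|\Psi_L\|\le C\tau$ for all $L$. Moreover $\nu(\bar\Psi_L)=\frac\tau L\,\nu(|M_Q|_2^2)$ for every translation-invariant $\nu$.

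Let $\nu_L$ be a phase of $\Phi+\Psi_L$. If $\tau$ is small, the conclusion of Theorem 2.1 gives
$$\nu_L\big(|M_Q|_2^2\big)\ge|\nu_L(f)|_2^2\ge1-\eta.$$
So $p(\Psi_L)\le p(0)-\frac\tau L(1-\eta)$. The inequality $F_{\Psi_L}(\nu)\le p(\Psi_L)$ now gives the claim. ∎

## 6. Proof of Theorem 2.5

### 6.1. The effective interaction

Let $\mathsf S$ be the diagonal matrix with entries $s_x$. In a finite box, the trace over the fermions is proportional to
$$\exp\operatorname{Tr}\log\cosh\big(\tfrac\beta2(T+U\mathsf S)\big),$$
see [KL86]. We have $(T+U\mathsf S)^2=U^2(1+\mathsf A)$, where
$$\mathsf A:=U^{-1}(T\mathsf S+\mathsf ST)+U^{-2}T^2.$$
The logarithm of the weight is thus $\operatorname{Tr}\psi(\mathsf A)$, with
$$\psi(z)=\frac{\beta U}2\sqrt{1+z}+\log\frac{1+e^{-\beta U\sqrt{1+z}}}2.$$
On $|z|\le\frac12$ we have $|\arg\sqrt{1+z}|\le\pi/12$, so the last term is analytic and bounded, uniformly in $\beta U\ge0$. The Taylor coefficients of $\psi$ therefore satisfy
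$$\psi_n=\frac{\beta U}2\binom{1/2}n+O(2^n).$$

The effective interaction on $\mathbb Z^d$ is obtained by expanding $-\sum_x\sum_n\psi_n(\mathsf A^n)_{xx}$ into monomials in the spins and discarding constants. The entry $(\mathsf A^n)_{xx}$ is a polynomial of degree at most $n$ in the spins within distance $2n$ of $x$. Its coefficients have absolute sum at most $(C/U)^n$. It is even, because closed walks on $\mathbb Z^d$ have even length.

The term $n=1$ is constant. Up to a constant, the term $n=2$ is given by $\operatorname{Tr}\mathsf A^2=4U^{-2}\sum_{\{x,y\}}s_xs_y$, where the sum runs over edges. Since $\psi_2=-\beta U/16+O(1)$, this is an antiferromagnetic coupling of strength $\beta/(4U)+O(U^{-2})$.

Put $\sigma_x:=(-1)^{x_1+\dots+x_d}s_x$. An even interaction remains translation-invariant under this change of variables. We obtain the Ising ferromagnet with coupling $K=\beta/(4U)$, plus an even interaction $\Psi$. Uniformly for $K$ in bounded sets,
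$$\|\Psi\|\le\sum_{X\ni0}|X|\,e^{\operatorname{diam}X}\|\Psi_X\|_\infty\le C\big(U^{-2}+(1+\beta U)U^{-3}\big)=O(1/U).\tag{6.1}$$

### 6.2. The case $K>K_c$

By Proposition 2.4, Theorem 2.1 and (6.1), for large $U$ every phase has non-zero $\sigma$-magnetization. Since $\Psi$ is even, the spin flip of a phase is a second phase. In the variables $s_x$ this is checkerboard order. Hence $\limsup\beta_c(U)/U\le4K_c$.

### 6.3. The case $K<K_c$

We prove uniqueness for large $U$, uniformly in $0\le K\le K_0<K_c$, by the argument of Dobrushin and Shlosman [DS85].

The input is an inequality of Ding, Song and Sun [DSS23, Theorem 1.1]. For a ferromagnet on a finite graph in an arbitrary external field, changing a frozen spin $\sigma_y$ from $-1$ to $+1$ raises the mean of $\sigma_x$ by at most twice the zero-field correlation $\langle\sigma_x\sigma_y\rangle$.

Consider the Ising kernels in a cube $Q\ni0$, for two boundary conditions that differ at one site. By the inequality above and the monotone coupling, their Hamming transportation distance is at most the susceptibility $\chi(K_0)$. This is finite by [ABF87]. Fix $Q$ such that $\chi(K_0)\,b(Q)\le|Q|/2$, and let $D:=\operatorname{diam}Q$.

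For the perturbed kernel in $Q$, let $k_y$ be the largest transportation distance caused by changing the spin at $y\notin Q$. If $y$ is a nearest neighbor of $Q$, then $k_y\le\chi(K_0)+C|Q|^2\|\Psi\|$. Otherwise
$$k_y\le C|Q|\sum_{X\ni y,\ X\cap Q\ne\emptyset}\|\Psi_X\|_\infty.$$
By (6.1), we can fix $\kappa>0$ with $e^{2\kappa D}<4/3$ such that, for all large $U$,
$$\sum_yk_y\,e^{\kappa|y|}\le\tfrac34|Q|.$$

Given two Gibbs measures, choose a coupling that minimizes $\Sigma:=\sum_xe^{-\kappa|x|}\varrho_x$, where $\varrho_x$ is the probability of disagreement at $x$. Resampling $Q+z$ with an optimal coupling cannot decrease $\Sigma$. Hence
$$\sum_{x\in Q}\varrho_{x+z}\le e^{\kappa D}\sum_yk_y\,\varrho_{y+z}.$$
Multiplying by $e^{-\kappa|z|}$ and summing over $z$ gives $\Sigma\le\frac34e^{2\kappa D}\Sigma$. So $\Sigma=0$, and the two measures coincide. Therefore $\liminf\beta_c(U)/U\ge4K_c$. ∎

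## Appendix A. The Peierls estimate

*Proof of Lemma 4.1.* Let $g_q:=D_q+f_q-1-2\theta$. Then $\mu_j(g_q)\le-\theta$ for every $j$. If $\nu_t\in\mathcal G(-t[g_q])$, then
$$p(-t[g_q])\le t\,\nu_t(g_q),$$
and by (2.4) this is negative for small $t>0$. Finite-volume pressures converge uniformly in the boundary condition. So the exponential Chebyshev inequality gives $c_\theta>0$ such that, for large $L$ and all boundary conditions,
$$\pi_B\Big(\sum_{x\in B}g_q\circ\vartheta_x\ge0\Big)\le e^{-c_\theta L^d}.\tag{A.1}$$
Note that $B$ is $q$-good if this sum is negative and $|M_B-u_q|\le\theta$.

Put $\kappa:=\theta/(2rC_f)$, and fix an integer $m$ with $\kappa\,m\,\tau(\theta/2)\ge1$. Take $L=mk$ with $k$ large, and divide each block into $m^d$ *subcubes* of side $k$. We claim that if $B$ is defective, one of the following holds.

1. Some block $B'\subset B^*$ has $\sum_{x\in B'}g_q\circ\vartheta_x\ge0$ for some $q$.
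2. At least $\kappa m^d$ subcubes of $B^*$ are $\frac\theta2$-mixed.
3. $B^*$ contains at least $c\,(\kappa m^d)^{1-1/d}$ disjoint $\frac14$-mixed cubes of side $k$.

Suppose that 1 and 2 fail. Say that a subcube has *class $q$* if its order parameter is within $\theta/2$ of $u_q$. If all classes but one, say $q$, had fewer than $\kappa m^d$ subcubes in $B^*$, every block $B'\subset B^*$ would satisfy
$$|M_{B'}-u_q|\le\theta/2+r\kappa C_f=\theta.$$
All these blocks would be $q$-good, which is impossible. So two classes $q\ne q'$ each have at least $\kappa m^d$ subcubes.

Split the subcubes of $B^*$ according to whether the average of $f_q$ is at least $\frac12$. Both parts have at least $\kappa m^d$ elements. By the edge-isoperimetric inequality in a cube [BL91], at least $c\,(\kappa m^d)^{1-1/d}$ pairs of subcubes share a face and lie in different parts. A fixed fraction of these pairs can be chosen disjoint.

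In each pair, slide one subcube onto the other by unit steps. Each step changes the average of $f_q$ by at most $2C_f/k$. For large $k$, some intermediate cube has this average strictly between $\frac14$ and $\frac34$, and is therefore $\frac14$-mixed. This proves the claim.

Now let $\Delta$ be non-empty. Choose at least $7^{-d}\#\Delta$ of its blocks at mutual distances at least $7$. If they are all defective, one of the three alternatives holds for a set of $N\ge7^{-d}\#\Delta/3$ of them. There are at most $3\cdot2^{\#\Delta}$ choices for the alternative and the set. Since $m$ is fixed, there are $e^{o(L^{d-1})N}$ choices for the blocks, indices or cubes that witness it.

For a given choice, the probability is bounded as follows.

1. By (A.1) and the DLR equation, it is at most $e^{-c_\theta L^dN}$.
2. By (1.2), it is at most $\exp\big(-\tau(\theta/2)\,\kappa m^dk^{d-1}N\big)\le e^{-L^{d-1}N}$.
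3. By (1.2), it is at most $\exp\big(-c\,\tau(1/4)\,\kappa^{1-1/d}L^{d-1}N\big)$.

The constant $\tau(1/4)$ does not depend on $\theta$. Hence (4.1) holds for all large $k$. ∎

## Appendix B. Examples

We prove Proposition 2.4. Let $\mu^\pm$ be the plus and minus states at coupling $K$, and let $m:=\mu^+(\sigma_0)>0$. We take $f_\pm:=\frac12(1\pm\sigma_0/m)$.

### B.1. The Ising model

The only phases are $\mu^\pm$. This is proved in [Ai80, Hi81] for $d=2$ and in [Bo06] for $d\ge3$. The plus and minus states are Bernoulli at every temperature, a result going back to Ornstein and Weiss; see [HJL02] for a proof. This gives (H1) and (H2).

For (H3) we use the following property of the random-cluster model with cluster weight $2$ at coupling $K$. For every $\delta>0$ there are $l$ and $c_\delta>0$ such that, in a cube $Q$ of large side $L$ and under any boundary condition, the following holds with probability at least $1-e^{-c_\delta L^{d-1}}$:

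> $(\ast)$ One cluster of the configuration inside $Q$ has size within $\delta L^d$ of $mL^d$, and the other clusters of diameter larger than $l$ cover at most $\delta L^d$ sites.

For $d\ge3$ this is [Pi96, Theorem 1.2]. It applies to all $K>K_c$ because the slab threshold equals the critical point [Bo05] and the free and wired measures coincide [Bo06]. For $d=2$ it is proved in [CM04] under exponential decay of dual connectivities, which holds by [ABF87].

Realize $\mu^+$ by the Edwards–Sokal coupling, and suppose that $(\ast)$ holds in $Q$. The clusters of diameter at most $l$ that touch the boundary of $Q$ cover $O(lL^{d-1})$ sites. The remaining small clusters receive independent symmetric signs. By Hoeffding's inequality, their total magnetization is at most $\delta L^d$ in absolute value, except with probability exponentially small in $L^d$.

Outside these exceptional events, the mean spin in $Q$ is within $4\delta$ of $m$ or of $-m$. If $\delta=\theta m/2$, the cube is then not $\theta$-mixed.

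For disjoint cubes, the bounds on the failure of $(\ast)$ multiply by the domain Markov property. Given the bonds, the sign events in different cubes are independent. This proves (1.2) with $\mu=\mu^+$.

### B.2. A critical end point

Consider a phase of two uncoupled Ising models, with couplings $K$ and $K'\ge K_c$. Its marginals are phases, hence plus or minus states, hence extremal Gibbs measures. The conditional law of $\sigma'$ given $\sigma$ is almost surely a Gibbs measure, and its average is extremal. So it is constant, and the phase is a product.

At $K'=K_c$ the second model has a unique Gibbs measure (see [ADS15] and the references there). This measure is the plus state, and is therefore Bernoulli. Thus (H1) and (H2) hold with $r=2$, and (H3) is inherited from $\sigma$. This proves part 2.

Since $f_++f_-=1$, a field $h\cdot f$ is a constant plus a multiple of $\sigma_0$. Adding a constant shifts $p_+$ and $p_-$ equally. So Theorem 2.2 shows that $\mathsf h$ is well defined and Lipschitz near $0$.

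Let $\Psi_0$ raise the second coupling to $K'>K_c$, with $K'-K_c$ small, and let $m'>0$ be the spontaneous magnetization at $K'$. The phases of $\Phi+\Psi_0$ are the four products, and $\mathsf h(\Psi_0)=0$. For $a,b\in\mathbb R$ put
$$\Psi_t:=\Psi_0-t\,[a\,\sigma_0\sigma_0'+b\,\sigma_0'].$$

Let $t\downarrow0$ along a sequence such that $\mathsf h(\Psi_t)/t$ converges to some $h'$. Passing to a subsequence, we may assume that a phase of each type for the perturbation $\Psi_t-\mathsf h(\Psi_t)[\sigma_0]$ converges as well. By (2.3) and (2.4), both limits maximize
$$\nu\big(a\,\sigma_0\sigma_0'+b\,\sigma_0'+h'\sigma_0\big)$$
over $\mathcal G(\Psi_0)$. Their $\sigma$-magnetizations have opposite signs. So the maximum is attained both by a product with first factor $\mu^+$ and by a product with first factor $\mu^-$. That is,
$$h'm+m'|b+am|=-h'm+m'|b-am|.$$
The one-sided directional derivative of $\mathsf h$ at $\Psi_0$ is therefore
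$$h'=\frac{m'}{2m}\big(|b-am|-|b+am|\big).$$
This is not linear in $(a,b)$, which proves part 3. ∎
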